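\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\mc}{\mathcal}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lev}{lev}

\begin{document}
\title{Effectivity of motives and Hecke eigenforms without rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

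\begin{abstract}
The local systems produced by rigid Hecke eigensheaves have very economical geometric realizations: the representation of highest weight $\lambda$ occurs in the cohomology of a variety of dimension $\langle 2\rho,\lambda\rangle$. We show that for $\GL_r$ this holds without any rigidity, up to an additive constant. If $V$ is a geometrically irreducible local system of geometric origin on a curve in characteristic zero, then a tensor product of Schur functors of fibers of $V$, of bounded total degree, occurs in dimension at most $\sum\langle 2\rho,\lambda_i\rangle+c$, where $c$ depends only on $V$. When $V$ is Hodge-regular, this is Grothendieck's effectivity conjecture for all of these Galois representations, up to one bounded error.
\end{abstract}
\maketitle

\section{Background: effectivity of motives}

The classical Kuga--Satake construction asserts two things about the spin representation attached to a $K3$ surface. It occurs in the cohomology of an algebraic variety, and it occurs in $H^1$, the lowest degree that its Hodge numbers permit. Patrikis conjectures a general form of the first assertion, and in \cite{Pat} he constructs the predicted lifts for Yun's local systems \cite{Yun}. His construction also has a counterpart of the second assertion. By \cite[Proposition 6.2]{Pat}, the Galois representation of highest weight $\lambda$ lies in the intersection cohomology of a variety \'etale over an affine Schubert variety, and so of dimension only $\langle 2\rho,\lambda\rangle$. This comes from the rigidity of the automorphic datum, which makes the Hecke eigensheaf explicit.

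This paper is about the second assertion, for local systems that need not be rigid. We do not prove Patrikis's lifting conjecture: our local systems are assumed to come from geometry, and we ask in what dimension their tensor constructions occur.

Throughout, $k$ is a finitely generated field of characteristic zero, and a Galois representation is a continuous finite-dimensional $\Qlb$-representation of $\Gamma_k=\mathrm{Gal}(\bar k/k)$. The following is a Galois-theoretic variant of Arapura's motivic dimension \cite{Ara}.

\begin{defn}
The \emph{motivic dimension} $\delta(M)\in\Z_{\geq0}\cup\{\infty\}$ of a Galois representation $M$ is the least $d$ such that every irreducible subquotient of $M$ is a subquotient of some $H^i_c(Y_{\bar k},\Qlb)(m)$, with $Y$ a separated $k$-scheme of finite type and of dimension at most $d$.
\end{defn}

If $k$ is a number field and $M$ is Hodge--Tate and pure of weight $w$, let $\lev(M)$ be the maximum of $|2h-w|$ over the Hodge--Tate weights $h$ of $M$ at all embeddings $k\to\Qlb$. Here $\Qlb(-1)$ has Hodge--Tate weight $1$. The Hodge--Tate decomposition and Lemma \ref{formal}(1) below give $\lev(M)\leq\delta(M)$. The generalized Hodge conjecture and the Tate conjecture predict that there is no other obstruction.

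\begin{conj}[Effectivity; compare \cite{Gro}]\label{effconj}
If $k$ is a number field, $M$ is pure, and $\delta(M)<\infty$, then $\delta(M)=\lev(M)$.
\end{conj}

For a dominant weight $\lambda=(\lambda^1\geq\dots\geq\lambda^r)$ of $\GL_r$, put
\[
|\lambda|=\sum_j\lambda^j,\qquad \langle2\rho,\lambda\rangle=\sum_j(r+1-2j)\lambda^j.
\]
If $V$ is a lisse sheaf of rank $r$, let $V_\lambda$ be the sheaf obtained from $V$ by the representation of highest weight $\lambda$, and let $V_{\lambda,x}$ be its fiber at a point $x$. Our main result is the following.

\begin{thm}\label{main}
Let $U$ be a smooth geometrically connected curve over $k$, with generic point $\eta$. Let $V$ be a geometrically irreducible lisse $\Qlb$-sheaf of rank $r$ on $U$ that is of geometric origin, in the sense that $\delta(V_\eta)<\infty$. There is a constant $c$ with the following properties.
\begin{enumerate}
\item Let $k'/k$ be finitely generated, let $x_1,\dots,x_N\in U(k')$, and let $\lambda_1,\dots,\lambda_N$ be dominant weights with $-r<\sum_i|\lambda_i|<r$. Then
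\[
\delta\Big(\bigotimes_{i=1}^N V_{\lambda_i,x_i}\Big)\leq\sum_{i=1}^N\langle2\rho,\lambda_i\rangle+c.
\]
If $\det V$ is a Tate twist of a character of finite order, the condition on $\sum_i|\lambda_i|$ can be dropped.
\item Let $j\colon U\to X$ be the smooth compactification. If $|\lambda|=0$, then
\[
\delta\big(H^1(X_{\bar k},j_*V_\lambda)\big)\leq\langle2\rho,\lambda\rangle+c.
\]
\end{enumerate}
\end{thm}

The points $x_i$ need not be distinct, and $c$ does not depend on $k'$, $N$, the $x_i$ or the $\lambda_i$. The dimension of the family in which $V$ happens to be given affects only $c$. In the regular case the main term is best possible.

\begin{cor}\label{sharp}
Let $M=\bigotimes_iV_{\lambda_i,x_i}$ be as in Theorem \ref{main}(1), and let $w$ be the weight of $V$.
\begin{enumerate}
\item Suppose that $k'$ is a number field and that, at some embedding of $k'$, every $V_{x_i}$ has the $r$ consecutive Hodge--Tate weights $\frac{w-r+1}2,\dots,\frac{w+r-1}2$. Then
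\[
\lev(M)\leq\delta(M)\leq\lev(M)+c.
\]
\item Suppose that $V$ has regular unipotent local monodromy at some point of $X-U$, and that $(x_1,\dots,x_N)$ is the generic point of $U^N$. Then
\[
\sum_i\langle2\rho,\lambda_i\rangle\leq\delta(M)\leq\sum_i\langle2\rho,\lambda_i\rangle+c.
\]
\end{enumerate}
\end{cor}

For example, take any one-parameter family of Calabi--Yau threefolds $Y_x$ with $h^{2,1}=1$ and absolutely irreducible monodromy on $H^3$. The representation $\bigotimes_{i=1}^N\wedge^2H^3(Y_{x_i})$ is given on a variety of dimension $6N$. Conjecture \ref{effconj} predicts dimension $4N$, and we obtain $4N+c$. We do not know how to remove $c$, so Conjecture \ref{effconj} itself remains open for these representations.

The bound has familiar numerical shadows. Griffiths transversality implies that an irreducible complex variation of Hodge structure has no gaps in its Hodge numbers. V.~Lafforgue \cite{VLaf} and Drinfeld--Kedlaya \cite{DK} prove the corresponding bounds for Newton slopes. Theorem \ref{main} says that, up to $c$, the same bound holds for the dimensions of varieties. For curves over a finite field, bounds of this kind are supplied by moduli spaces of shtukas \cite{Laf}. These are defined using Frobenius and have no counterpart in characteristic zero. There, apart from explicit constructions such as \cite{Yun,Pat}, the closest work we know is F\ae rgeman's \cite{Fae} on motivic Hecke eigensheaves for rigid local systems.

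We now summarize the proof. Reduce $V$ to a finite field, where L.~Lafforgue's theorem attaches to it a newform $f$. A sufficiently high coefficient of the Rankin--Selberg series against $V$ is a Hecke operator $P$. It kills the whole automorphic spectrum apart from the twists of $f$, because all the other $L$-functions are polynomials of bounded degree. Hence the trace of $\Theta P$, for another Hecke operator $\Theta$, computes the eigenvalue of $\Theta$ on $f$. This trace counts closed chains of modifications of vector bundles, with weights built from boundedly many copies of $V$. The varieties of such chains are defined over $k$, and Chebotarev's theorem turns the trace identity into an identity of virtual Galois representations. Its part of highest weight is the representation we want.

The operator $P$ is not new. It is the function-theoretic form of the averaging functor defined by Laumon's sheaf \cite{Lau,FGV}, and its vanishing on the rest of the spectrum is the mechanism behind \cite{FGV,Gai}. See \cite{Lys} for the geometric Rankin--Selberg method, and \cite{ALB} for averaging functors applied to eigensheaves in the local setting. What we add is its use, uniformly over all reductions, as a substitute for rigidity.

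\section{Motivic dimension and trace functions}

\begin{lemma}\label{formal}
\begin{enumerate}
\item In the definition of $\delta$ one may take $Y$ smooth and projective.
\item We have $\delta(M^\vee)=\delta(M)$ and $\delta(M\otimes M')\leq\delta(M)+\delta(M')$.
\item Restriction to a finitely generated extension of $k$ does not increase $\delta$. Restriction to a finite extension preserves it.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows by induction on $\dim Y$ from resolution of singularities and the long exact sequence of an open subscheme. Part (2) then follows from Poincar\'e duality and the K\"unneth formula. The first assertion of (3) is clear. For the second, $M$ embeds in the induction of its restriction to $\Gamma_{k'}$, and inducing the cohomology of a $k'$-scheme gives the cohomology of the same scheme viewed over $k$.
\end{proof}

A \emph{model} of $k$ is an integral affine scheme $B$, smooth over $\Z[1/\ell]$, with function field $k$. For a closed point $b\in B$, we write $\kappa$ for the residue field, $q$ for its cardinality, and $\Fr$ for the geometric Frobenius. We consider functions of $b$, and identify two of them if they agree after $B$ is shrunk. A Galois representation $M$ that is unramified on some model defines a function $\tr M\colon b\mapsto\tr(\Fr\mid M)$.

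\begin{defn}
Let $\mc R_d$ be the $\Qlb$-span of the functions $\tr M$, for $M$ irreducible with $\delta(M)\leq d$.
\end{defn}

This space is stable under multiplication by $q^{\pm1}$. By Chebotarev's theorem for schemes of finite type over $\Z$ \cite{Ser}, the trace functions of distinct irreducible representations are linearly independent. We use this in the following form.

\begin{lemma}\label{weights}
Let $K$ be a virtual sum of pure representations with $\tr K\in\mc R_d$. If the part of $K$ of some given weight is $\pm[M]$ for an actual representation $M$, then $\delta(M)\leq d$.\qed
\end{lemma}

Next we describe a supply of elements of $\mc R_d$. Let $U_0$ be a smooth geometrically connected curve over $k$, and let $p\colon Y\to U_0$ be smooth and projective of relative dimension $e$. Let $V$ be a geometrically irreducible subquotient of $\mc N=R^ip_*\Qlb(m)$, of rank $r$. Write $e_j(V_z)$ for the trace of Frobenius at a closed point $z$ on $\wedge^jV$. For a partition $\alpha$ with parts at most $r$, put $e_\alpha=\prod_ue_{\alpha_u}$ and $\wedge^\alpha V=\bigotimes_u\wedge^{\alpha_u}V$.

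Fix finitely many triples $(m_a,\alpha_a,c_a)$, where $m_a\geq0$ and $c_a$ are integers and $\alpha_a$ is such a partition. Put $n=\sum_am_a|\alpha_a|$. Let $C$ be the variety of tuples $D=(D_a)$ of pairwise disjoint reduced divisors on $U_0$ with $\deg D_a=m_a$. After spreading out over a model, define for $D\in C(\kappa)$
\begin{equation}\label{weight}
\omega(D)=\prod_a\ \prod_{z\in D_a}c_a\,e_{\alpha_a}(V_z),
\end{equation}
where $z$ runs over closed points.

\begin{lemma}\label{sums}
Let $Z$ be a separated $k$-scheme of finite type with a morphism $D\colon Z\to C$. Then the function $b\mapsto\sum_{y\in Z(\kappa)}\omega(D(y))$ lies in $\mc R_{\dim Z+ne}$.
\end{lemma}
\begin{proof}
Ordering the points of each $D_a$ gives a finite \'etale cover $\widetilde C\to C$ with group $S=\prod_aS_{m_a}$. The closed points of $D_a$ correspond to the cycles of Frobenius in $S_{m_a}$. So the product of the constants $c_a$ in (\ref{weight}) is the value at Frobenius of a fixed class function on $S$, which is a linear combination of irreducible characters $\xi$. The remaining product is the trace function of the sheaf $\mc V$ on $C$ obtained by descending $\boxtimes_a(\wedge^{\alpha_a}V)^{\boxtimes m_a}$ from $\widetilde C$. By the trace formula and base change over a small enough model, it suffices to show that
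\[
\delta\big(H^*_c(Z_{\bar k},D^*(\xi\otimes\mc V))\big)\leq\dim Z+ne.
\]
Let $\widetilde Z=Z\times_C\widetilde C$. Map it to $U_0^n$ by repeating each point of $D_a$ exactly $|\alpha_a|$ times. The cohomology above is a direct summand of a sum of copies of $H^*_c(\widetilde Z_{\bar k},V^{\boxtimes n})$.

The sheaf $\mc N$ is geometrically semisimple \cite[4.2.6]{Del71}. So its geometrically $V$-isotypic part is a direct summand over $k$, of the form $V\otimes W$ with $W=\Hom_{U_{0,\bar k}}(V,\mc N)$. As $V$ is a subquotient of $\mc N$, the trivial representation is a subquotient of $W$. Moreover $R^ip_*\Qlb[-i]$ is a direct summand of $Rp_*\Qlb$ \cite{Del68}. It follows that $H^j_c(\widetilde Z_{\bar k},V^{\boxtimes n})$ is a subquotient of
\[
H^{j+ni}_c\big((\widetilde Z\times_{U_0^n}Y^n)_{\bar k},\Qlb\big)(nm).
\]
The scheme appearing here has dimension at most $\dim Z+ne$.
\end{proof}

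\section{Our setting}\label{setting}

Let $U\subset X$ and $V$ be as in Theorem \ref{main}, and let $g$ be the genus of $X$. By Lemma \ref{formal}(1), there are a dense affine open $U_0\subset U$ and a smooth projective $p\colon Y\to U_0$, of relative dimension $e$ say, such that $V|_{U_0}$ is a subquotient of some $R^ip_*\Qlb(m)$. Let $s=\#(X-U_0)(\bar k)$. \emph{Our constant $c$ will depend only on $r,g,s,e$.} These numbers are unchanged by extension of $k$. By Lemma \ref{formal}(3) we may therefore assume that $k'=k$, that the points of $X-U_0$ are rational, and that there is a point $o\in U_0(k)$.

Let
\[
\n=\sum_{x\in X-U}n_x\,x,\qquad n_x=r-\dim V^{I_x},
\]
where $I_x$ is the geometric inertia group. Thus $\deg\n\leq rs$. Choose a model $B$ over which $X$ and $p$ extend to smooth projective morphisms, and the points of $X-U_0$ extend to disjoint sections. We also require that $o$ and the $x_i$ extend to sections of $U_0$ and $U$ respectively. The sheaf $V$ extends to the model of $U_0$, as a subquotient of $R^ip_*\Qlb(m)$, and then to the model of $U$ by purity of the branch locus. It is pure of weight $w=i-2m$ by \cite[3.3.9, 1.8.10]{Del80}. By the specialization theorem for the tame fundamental group \cite[XIII]{SGA1}, its reduction $V_b$ at each closed point $b$ is geometrically irreducible and tame, with Artin conductor $\n$.

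Fix $b$ and an isomorphism $\Qlb\cong\CC$. Let $F$ be the function field of $X_\kappa$ and $\mathbb A$ its ring of ad\`eles. Let $\Bun$ be the stack of pairs $(E,\phi)$, where $E$ is a vector bundle of rank $r$ on $X$ and $\phi\colon E\to\mc O_\n$ is a surjection. We usually omit $\phi$ from the notation. We have
\[
\Bun(\kappa)=\GL_r(F)\backslash\GL_r(\mathbb A)/K_1(\n),
\]
where $K_1(\n)$ consists of the integral matrices with last row congruent to $(0,\dots,0,1)$ modulo $\n$. For a closed point $z\in U_\kappa$, with residue field of cardinality $q_z$, and for $0\leq j\leq r$, define
\[
(T_{z,j}\varphi)(E)=\sum_{\substack{E(-z)\subset E'\subset E\\ \mathrm{length}_z(E/E')=j}}\varphi(E').
\]
These are commuting bounded operators on $L^2=L^2(\Bun(\kappa))$, in which $E$ has mass $1/|\Aut E|$. The operators $T_{z,r}$ are invertible. Given a lisse Weil sheaf $\sigma$ of rank $r$ on $U_\kappa$, we say that a function or an automorphic representation \emph{has parameter $\sigma$} if every $T_{z,j}$ acts on it by
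\begin{equation}\label{eigenvalue}
q_z^{-j(j-1)/2}\,e_j(\sigma_z).
\end{equation}

We need the following known results.
\begin{enumerate}
\item[(A)] Cuspidal automorphic representations of $\GL_m(\mathbb A)$ correspond bijectively to irreducible rank $m$ lisse Weil sheaves on dense open subsets of $X_\kappa$, compatibly with the local Langlands correspondence at every place \cite[Th\'eor\`eme VI.9, \S VII]{Laf}. They have multiplicity one \cite{Sha}.
\item[(B)] A cuspidal representation of conductor $\n$ has a one-dimensional space of $K_1(\n)$-invariants \cite{JPSS}.
\item[(C)] $L^2(\GL_r(F)\backslash\GL_r(\mathbb A))$ is the orthogonal sum of its cuspidal part and a direct integral of irreducible representations, each a constituent of a representation induced from a cuspidal representation of a proper Levi subgroup \cite{MW}.
\item[(D)] The local Langlands correspondence for $\GL_m$ preserves depth \cite[\S2.6]{ABPS}. In particular, if an irreducible representation has a nonzero vector fixed by the principal congruence subgroup of level $a\geq1$, then the upper ramification breaks of its parameter are at most $a-1$.
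\end{enumerate}

By (A) and (B), there is a cuspidal representation $\pi$ with parameter $V_b$, and $\pi^{K_1(\n)}$ is spanned by a single function $f$. Let $f^d$ be the restriction of $f$ to bundles of degree $d$, extended by zero. The support of $f^0$ is bounded uniformly in $b$, by Harder's argument, which we recall. Put
\[
m_0=r(2g+rs),\qquad h=r(m_0+1-g).
\]

\begin{lemma}\label{support}
Each $f^d$ has finite support. If $f^0(E)\neq0$, then $E(m_0o)$ is globally generated and $H^1(E(m_0o))=0$.
\end{lemma}
\begin{proof}
Let $E_1\subset E$ be a step of the Harder--Narasimhan filtration at which the slopes drop by more than $2g-2+\deg\n$. By Serre duality, $H^1(\mc Hom(E/E_1,E_1)(-\n))=0$. Represent $E$ by $\gamma\in\GL_r(\mathbb A)$, and let $N$ be the unipotent radical of the stabilizer of the generic fiber of $E_1$. The vanishing says that
\[
N(\mathbb A)=N(F)\cdot\big(N(\mathbb A)\cap\gamma K(\n)\gamma^{-1}\big),
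\]
where $K(\n)\subset K_1(\n)$ is the principal congruence subgroup. Thus $f(E)$ equals the constant term of $f$ along $N$ at $\gamma$, which is zero.

So on the support of $f$ all slopes lie within $(r-1)(2g+rs)$ of $\deg E/r$. This gives finiteness. In degree zero it shows that all slopes of $E(m_0o)$ are at least $2g$, which gives the second assertion.
\end{proof}

Let $Q$ be the scheme over $B$ classifying objects $E$ of $\Bun$ of degree zero, with $E(m_0o)$ globally generated and $H^1(E(m_0o))=0$, together with a basis of the $h$-dimensional space $H^0(E(m_0o))$. It is open in a vector bundle over an open subscheme of a Quot scheme, and is smooth of relative dimension
\begin{equation}\label{dimQ}
h^2+r^2(g-1)+r\deg\n\leq h^2+r^2(g+s).
\end{equation}
The group $\Aut E$ acts freely on bases. So each isomorphism class $E$ in the image of $Q(\kappa)$ has $|\GL_h(\kappa)|/|\Aut E|$ preimages.

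\section{The projector}

\subsection{Construction}
Put
\[
\check T_{z,j}=q_z^{-j(r-j)-j(j-1)/2}\,T_{z,r-j}T_{z,r}^{-1}.
\]
Up to the power of $q_z$, this operator sums over the modifications $E\subset E'\subset E(z)$ with $E'/E$ of length $j$. By (\ref{eigenvalue}), it acts by $e_j(\sigma_z^\vee)$ on anything with parameter $\sigma$. For a partition $\beta$ put $\check T_{z,\beta}=\prod_u\check T_{z,\beta_u}$.

There are integers $c_{\alpha\beta}$, indexed by pairs of partitions with parts at most $r$ and with $|\alpha|=|\beta|>0$, such that for all $r\times r$ matrices $A$ and $A'$
\[
\det(1-t\,A\otimes A')^{-1}=1+\sum_{\alpha,\beta}c_{\alpha\beta}\,e_\alpha(A)\,e_\beta(A')\,t^{|\alpha|}.
\]
Indeed, each coefficient on the left is an integral polynomial, separately symmetric in the eigenvalues of $A$ and of $A'$. Define Hecke operators $P_\nu$ by
\begin{equation}\label{euler}
\sum_{\nu\geq0}P_\nu t^\nu=\prod_{z\in U_{0,\kappa}}\Big(1+\sum_{\alpha,\beta}c_{\alpha\beta}\,e_\alpha(V_z)\,\check T_{z,\beta}\,t^{|\alpha|\deg z}\Big).
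\end{equation}
On anything with parameter $\sigma$, this series acts by the $L$-function $L(U_{0,\kappa},V_b\otimes\sigma^\vee,t)$. The value $(P_\nu\varphi)(E)$ depends only on the values of $\varphi$ in degree $\deg E+\nu$. We set
\[
n=r^2(2g+s+rs),\qquad P=P_n\,T_{o,r}^{\,n/r}.
\]
Then $P$ preserves degrees.

\subsection{The spectrum of $P$}
Let $H=H^1_c(U_{0,\bar k},V\otimes V^\vee)$. It is mixed of weights at most $1$ \cite{Del80}. We shrink $B$ so that its formation commutes with reduction. Define
\begin{equation}\label{epsilon}
\varepsilon=q^{\,n-n(r-1)/2}\,\det(\Fr\mid V_o)^{n/r}\,\det\big(1-\Fr\mid H(1)\big).
\end{equation}
This is nonzero, since $H(1)$ has negative weights.

\begin{prop}\label{projector}
We have $f^0\neq0$. On the functions in $L^2$ supported in degree zero, $P$ is $\varepsilon$ times the orthogonal projection onto $\CC f^0$.
\end{prop}
\begin{proof}
By (A), (B) and (C), we have an orthogonal decomposition $L^2=L^2_\pi\oplus L'$. Here $L^2_\pi$ is the contribution of the unitary twists of $\pi$ by characters $u^{\deg}$, and it is the closed span of the $f^d$. Both summands are graded by degree. The space $L'$ is a direct integral of the $K_1(\n)$-invariants of representations $\pi'$ that are either cuspidal and not such twists of $\pi$, or constituents of properly induced representations.

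Take such a $\pi'$ with nonzero invariants. It is a constituent of a representation induced from a cuspidal $\pi_1\otimes\dots\otimes\pi_l$, with $l\geq1$. By the Iwasawa decomposition and the normality of $K(\n)$ in the maximal compact subgroup, each $\pi_u$ has a nonzero vector fixed by its principal congruence subgroup of level $\n$. By (A), $\pi'$ has a parameter $\sigma$, which is a sum of $l$ irreducible Weil sheaves. By (D), the breaks of $\sigma$ at $x$ are at most $n_x$. As $V_b$ is tame, the Grothendieck--Ogg--Shafarevich formula gives
\begin{equation}\label{gos}
-\chi_c(U_{0,\bar\kappa},V_b\otimes\sigma^\vee)\leq r^2(2g-2+s+\deg\n)\leq n-2.
\end{equation}
The group $H^0_c$ vanishes because $U_0$ is affine. The group $H^2_c$ is dual, up to twist, to the space of geometric homomorphisms $V_b\to\sigma$. A nonzero one would be an isomorphism, since $V_b$ is geometrically irreducible of rank $r$. Then $l=1$ and $\sigma$ would be a constant twist of $V_b$, so $\pi'$ would be a twist of $\pi$, which we have excluded. Hence $L(U_{0,\kappa},V_b\otimes\sigma^\vee,t)$ is a polynomial of degree less than $n$. Therefore $P_n$ vanishes on $L'$.

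For $\sigma=V_b$ we have $H^2_c=\Qlb(-1)$, and
\[
L(U_{0,\kappa},V_b\otimes V_b^\vee,t)=\frac{\det(1-t\Fr\mid H)}{1-qt}.
\]
The estimate (\ref{gos}) applies here too and gives $\dim H<n$. So
\[
P_\nu f=q^\nu\det\big(1-\Fr\mid H(1)\big)\,f\qquad\text{for all }\nu\geq n.
\]
Together with (\ref{eigenvalue}) this gives $Pf=\varepsilon f$, and hence $Pf^0=\varepsilon f^0$. The displayed eigenvalues are nonzero, so $f^d\neq0$ implies $f^{d+\nu}\neq0$ for all $\nu\geq n$. Thus $f^d\neq0$ for some $d$ divisible by $r$. Applying a power of $T_{o,r}$ gives $f^0\neq0$.
\end{proof}

\section{The motives}

\subsection{Closed chains of modifications}
Consider a representation of the form
\begin{equation}\label{M}
M=\bigotimes_{u}\wedge^{j_u}V_{y_u}\otimes\bigotimes_{v}(\det V_{y'_v})^{-1},
\end{equation}
where the $y_u$ and $y'_v$ are points of $U(k)$ and $1\leq j_u\leq r$. Its \emph{degree} is $\sum_uj_u-\sum_vr$. Put
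\[
\Delta=\sum_uj_u(r-j_u),\qquad \Theta=\prod_uT_{y_u,j_u}\prod_vT_{y'_v,r}^{-1}.
\]
By (\ref{eigenvalue}), $\Theta f=\theta f$, where $\theta$ is $\tr M$ times a fixed integral power of $q$. Finally put
\[
c_1=2h^2+r^2(g+s)+nr+ne.
\]
This depends only on $r,g,s,e$.

\begin{prop}\label{count}
If $M$ has degree zero, then the function $b\mapsto|\GL_h(\kappa)|\,\varepsilon\,\theta$ lies in $\mc R_{\Delta+c_1}$.
\end{prop}
\begin{proof}
For $E$ of degree zero, let $1_E$ be the indicator function of its isomorphism class. Since $\Theta$ preserves degrees, Proposition \ref{projector} gives
\[
(\Theta P\,1_E)(E)=\varepsilon\,\theta\,\frac{|f(E)|^2}{|\Aut E|\,\|f^0\|^2}.
\]
By Lemma \ref{support}, the image of $Q(\kappa)$ contains the support of $f^0$. Summing over the isomorphism classes $E$ in this image, we obtain
\begin{equation}\label{trace}
\sum_E(\Theta P\,1_E)(E)=\varepsilon\,\theta.
\end{equation}

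We now expand the left-hand side using (\ref{euler}). Write $a=(\alpha_a,\beta_a)$ for the pairs of partitions occurring there, and $c_a$ for $c_{\alpha_a\beta_a}$. A \emph{type} $\tau$ is a family of integers $m_a\geq0$ with $\sum_am_a|\alpha_a|=n$. There are finitely many types. Each determines a variety $C_\tau$, of dimension $\sum_a m_a\leq n$, and a function $\omega_\tau$ as in (\ref{weight}). We have
\[
P_n=\sum_\tau q^{i_\tau}\sum_{D\in C_\tau(\kappa)}\omega_\tau(D)\,T_D,
\]
where the integers $i_\tau$ do not depend on $b$. The operator $T_D$ sums over chains with one step for each $a$ and each part $j$ of $\beta_a$. Such a step is a modification $E'\subset E''\subset E'(D_a)$ with $E''/E'$ locally free of rank $j$ over $\mc O_{D_a}$.

Let $Z_\tau$ be the scheme over $B$ classifying the following data:
\begin{itemize}
\item a point of $Q$, with underlying object $E$ of $\Bun$, and a point $D$ of $C_\tau$;
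\item a chain of modifications starting at $E$, consisting of those in $\Theta$, then the twist by $\mc O(-\frac nr\,o)$, and then those in $T_D$;
\item an isomorphism in $\Bun$ between the end of the chain and $E$.
\end{itemize}
All the modifications take place away from $\n$, so they transport the level structure.

The modifications in $\Theta$ form a tower of Grassmann bundles of relative dimension $\Delta$. Each step of $T_D$ is parametrized by the Weil restriction of a Grassmannian along the finite \'etale scheme $D_a$, of dimension $m_aj(r-j)\leq m_aj(r-1)$. These steps contribute at most $n(r-1)$ in all. The isomorphisms form an affine scheme of finite type over the scheme of chains. Its fibers have dimension at most $h^2$, because $\Aut E\subset\GL_h$. Thus $Z_\tau$ is separated and of finite type, and by (\ref{dimQ})
\[
\dim Z_{\tau,k}\leq\Delta+2h^2+r^2(g+s)+nr.
\]

Each class $E$ has $|\GL_h(\kappa)|/|\Aut E|$ preimages in $Q(\kappa)$. Each chain whose end is isomorphic to $E$ can be closed up in $|\Aut E|$ ways. So (\ref{trace}) becomes
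\begin{equation}\label{identity}
|\GL_h(\kappa)|\,\varepsilon\,\theta=\sum_\tau q^{i_\tau}\sum_{y\in Z_\tau(\kappa)}\omega_\tau(D(y)).
\end{equation}
Now apply Lemma \ref{sums} to each $Z_{\tau,k}\to C_{\tau,k}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Put $L=(\det V_o)^{\otimes n/r}$. Since $o\in U_0(k)$, we have $\delta(V_o)\leq e$, and so $\delta(L^{-1})\leq ne$. By (\ref{epsilon}), the function $|\GL_h(\kappa)|\,\varepsilon$ is, up to a fixed power of $q$, the trace of $[L]\cdot A$, where
\[
A=\prod_{u=1}^h\big(1-[\Qlb(u)]\big)\cdot\sum_{v\geq0}(-1)^v\big[\wedge^v(H(1))\big].
\]
Because $H(1)$ has weights at most $-1$,
\begin{equation}\label{A}
A=1-\big[\Gr^W_{-1}(H(1))\big]+(\text{terms of weight}\leq-2).
\end{equation}

Let $M$ be as in (\ref{M}), of degree zero. It is pure, and Proposition \ref{count} says that the trace of $[M\otimes L]\cdot A$ lies in $\mc R_{\Delta+c_1}$. By (\ref{A}), the part of highest weight is $[M\otimes L]$. Lemma \ref{weights} gives $\delta(M\otimes L)\leq\Delta+c_1$, and hence
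\begin{equation}\label{degzero}
\delta(M)\leq\Delta+c_1+ne.
\end{equation}

Suppose next that $M$ has degree $d$ with $|d|<r$. Let $J=V_o^{\otimes|d|}$ if $d\leq0$, and $J=(V_o^\vee)^{\otimes d}$ if $d>0$. As $V_o^\vee=\wedge^{r-1}V_o\otimes(\det V_o)^{-1}$, the representation $M\otimes J$ is of the form (\ref{M}) and of degree zero, with $\Delta$ increased by $|d|(r-1)$. Also $M$ is a summand of $(M\otimes J)\otimes J^\vee$, and $\delta(J^\vee)\leq|d|e$. So (\ref{degzero}) gives
\[
\delta(M)\leq\Delta+c,\qquad\text{where}\quad c=c_1+ne+r(r+e).
\]

For a dominant weight $\lambda$, the sheaf $V_\lambda$ is a direct summand of
\[
\mc M_\lambda=\bigotimes_{j=1}^{r-1}(\wedge^jV)^{\otimes(\lambda^j-\lambda^{j+1})}\otimes(\det V)^{\lambda^r}.
\]
This tensor product has degree $|\lambda|$, and
\[
\sum_{j=1}^{r-1}(\lambda^j-\lambda^{j+1})\,j(r-j)=\langle2\rho,\lambda\rangle.
\]
Taking $M=\bigotimes_i\mc M_{\lambda_i,x_i}$ proves the inequality in (1). If $\det V$ is a Tate twist of a character of finite order, then all powers of $\det V_{x_1}$ have motivic dimension zero. Tensoring with one of them brings the degree into the required range and does not change $\langle2\rho,\lambda_1\rangle$. This completes (1).

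For (2), take $M=\mc M_{\lambda,x}$ and let $x$ vary over $U_0$. The proof of (\ref{identity}) is valid for every $x\in U_0(\kappa)$, and the schemes $Z_\tau$ are the fibers of schemes over $U_0$. Summing over $x$ and applying Lemma \ref{sums} to the total spaces, we find that the trace of
\[
\big([H^2_c(U_{0,\bar k},\mc M_\lambda)]-[H^1_c(U_{0,\bar k},\mc M_\lambda)]\big)\cdot A\cdot[L]
\]
lies in $\mc R_{\langle2\rho,\lambda\rangle+c_1+1}$. Since $|\lambda|=0$, the sheaf $\mc M_\lambda$ is pure of weight zero. So $H^2_c$ is pure of weight $2$, and $H^1_c$ has weights at most $1$, with weight one quotient $H^1(X_{\bar k},j_*\mc M_\lambda)$ \cite{Del80}. By (\ref{A}), the weight one part of the product of the first two factors is
\[
-\big[H^1(X_{\bar k},j_*\mc M_\lambda)\big]-\big[H^2_c(U_{0,\bar k},\mc M_\lambda)\otimes\Gr^W_{-1}(H(1))\big].
\]
The two terms have the same sign, so Lemma \ref{weights} applies. Removing $L$ as before, we get
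\[
\delta\big(H^1(X_{\bar k},j_*\mc M_\lambda)\big)\leq\langle2\rho,\lambda\rangle+c_1+1+ne\leq\langle2\rho,\lambda\rangle+c.
\]
Passing to the summand $V_\lambda$ proves (2).\qed

\subsection{Proof of Corollary \ref{sharp}}
In case (1), $M$ is pure of weight $w\sum_i|\lambda_i|$. Its largest Hodge--Tate weight at the given embedding is
\[
\frac12\Big(w\sum_i|\lambda_i|+\sum_i\langle2\rho,\lambda_i\rangle\Big).
\]
Therefore $\sum_i\langle2\rho,\lambda_i\rangle\leq\lev(M)\leq\delta(M)$, and Theorem \ref{main} gives the upper bound.

In case (2), we may assume that the point $x$ with regular unipotent monodromy is rational. Consider the valuation of $k(U^N)$ given by the order of vanishing at $(x,\dots,x)\in X^N$. Its inertia group acts on each $V_{x_i}$ by a regular unipotent element. So the logarithm $\mathsf N$ of the monodromy on $M$ satisfies $\mathsf N^{\Delta}\neq0$, where $\Delta=\sum_i\langle2\rho,\lambda_i\rangle$. The same holds on the semisimplification of $M$, because $M$ is geometrically semisimple. On the other hand, the local monodromy theorem gives $\mathsf N^{d+1}=0$ on the cohomology of any smooth projective variety of dimension at most $d$. By Lemma \ref{formal}(1), $\delta(M)\geq\Delta$. The upper bound is again Theorem \ref{main}.\qed

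\begin{rmk}
\begin{enumerate}
\item Let $V$ be geometrically irreducible and of geometric origin on a smooth variety $S$ of any positive dimension. By the Lefschetz theorem for fundamental groups \cite[II.1.2]{GM}, a general linear projection presents $k(S)$ as the function field of a curve over a finitely generated field, on which $V$ is still geometrically irreducible. Hence $\delta(V_{\lambda,\eta})\leq\langle2\rho,\lambda\rangle+c$ at the generic point of $S$, for all $\lambda$ with $-r<|\lambda|<r$.
\item The weight $\rho$ in Theorem \ref{main} is that of $\GL_r$. In \cite{Yun,Pat} it is that of a smaller group containing the monodromy, which gives a stronger bound. We expect the stronger bound to hold in general up to a constant, but we have not proved it.
\item The argument identifies Galois representations through their traces. It produces varieties of the stated dimensions, but no algebraic correspondences between them and the original family. It therefore concerns the effectivity part of the generalized Hodge and Tate conjectures, and does not establish the predicted supports.
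\end{enumerate}
\end{rmk}

\end{document}
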